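\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\title{Commuting operator spaces: \\ Kwapie\'n's theorem and Grothendieck's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\OH}{\mathrm{OH}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\proj}{\mathbin{\widehat{\otimes}}}

\begin{document}

\maketitle

\begin{abstract}
The pairs of infinite-dimensional operator spaces whose Haagerup tensor product is commutative are determined. The flip $E \otimes_h F \to F \otimes_h E$ is a complete isomorphism if and only if both spaces are completely isomorphic to interpolated column-row Hilbert spaces $(\cH_c,\cH_r)_\theta$ with the same $\theta$. This is used to solve the operator space form of Grothendieck's problem on tensor products: the minimal and projective products of $E$ and $F$ coincide completely only when both spaces are column spaces or both are row spaces. The non-commutative Kwapie\'n theorem for quantized orthonormal systems is also extended from the Schatten class $S^2(E)$ to arbitrary Haagerup products of coefficients.
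\end{abstract}

\section{Introduction}

Kwapie\'n's theorem \cite{K} recognizes Hilbert spaces among Banach spaces by the validity of a vector-valued Plancherel inequality. In the category of operator spaces the question has a second half. A Hilbert space $\cH$ carries many operator space structures, and one wants to know which of them are distinguished and by what property. The best known are the column and row structures $\cH_c$, $\cH_r$ and Pisier's space $\OH$. They are the points $\theta = 0$, $1$ and $1/2$ of the complex interpolation scale $\cH[\theta] = (\cH_c,\cH_r)_\theta$.

Garc\'{\i}a-Cuerva and Parcet \cite{GP} introduced quantized orthonormal systems and showed that type $2$ and cotype $2$ with respect to them characterize $\OH$; see also \cite{A}. The coefficients of their series are measured in $S^2(E) = \OH \otimes_h E \otimes_h \OH$, so $\OH$ is already present in the hypothesis. One way to read their result is that a space which can be moved across $\OH$ in a Haagerup tensor product is itself an $\OH$ space. This suggests removing $\OH$ from the hypothesis and asking which operator spaces can be moved across each other.

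Our main result, theorem \ref{Main}, answers this question. \emph{Let $E$ and $F$ be infinite-dimensional operator spaces. The flip $E \otimes_h F \to F \otimes_h E$ is a complete isomorphism if and only if there are $0 \le \theta \le 1$ and Hilbert spaces $\cH$, $\cK$ such that $E$ and $F$ are completely isomorphic to $\cH[\theta]$ and $\cK[\theta]$.} No Hilbertian structure, homogeneity or exactness is assumed. The distances are bounded by a fixed power of the norms of the two flips, so the completely isometric statement holds too.

The theorem has two main consequences. Grothendieck \cite{G} conjectured that the injective and projective tensor products of two Banach spaces agree only when one of them is finite-dimensional, and Pisier \cite{P0} disproved this. For operator spaces there are two evident exceptions, a pair of column spaces and a pair of row spaces. In theorem \ref{Grothendieck} we show that there are no others, so Pisier's phenomenon has no completely isomorphic counterpart. The second consequence, theorem \ref{Kwapien}, is a Kwapie\'n theorem with no reference space: an infinite-dimensional $E$ lies on the scale $\cH[\theta]$ if and only if the Banach space $E \otimes_h E \otimes_h E$ has type $2$ and cotype $2$. In corollary \ref{Systems} we express this in terms of quantized orthonormal systems.

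The closest earlier results that we know concern special classes of spaces, or isometries. Kumar and Sinclair \cite{KS} decided when the Haagerup and projective norms are equivalent for two $C^*$-algebras, and Crisp \cite{C} computed the norm of the flip for commutative $C^*$-algebras. Oikhberg and Pisier \cite{OP} characterized finite-dimensional row and column spaces by an isometric identity between two tensor norms on $E^* \otimes E$. Isomorphic descriptions of spaces built from rows and columns were obtained by Pisier and Shlyakhtenko \cite{PS} under exactness assumptions, and by Junge and Xu \cite{JX} under embedding assumptions.

The commutative ancestor of our theorem is the fact that two mixed norms on Banach lattices can be interchanged essentially only for $L^p$; see \cite{S}. Lemmas \ref{Columns} and \ref{Exponents} follow the multiplicativity argument of Zippin \cite{Z} used in that theory. They control only rows and columns, which do not determine an operator space structure. To reach all matrices we split the space on which a matrix acts by a random unitary. This device is borrowed from the decoupling method of quantum information theory \cite{ADHW}, and it identifies the structure up to logarithmic factors. The logarithms are then removed by taking tensor powers, in the spirit of \cite{AN}, by means of the supermultiplicativity established in proposition \ref{Super}.

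The reader is expected to know the elements of operator space theory, for which we refer to \cite{ER} and \cite{P3}. The scale $\cH[\theta]$ is studied in \cite{P1}.

\section{Commuting pairs and homogeneous models}

All spaces are complex. We write $M_{a,b}$ for the $a \times b$ matrices, $\eps_1,\eps_2,\ldots$ for the unit column vectors and $e_1,e_2,\ldots$ for the basis of $\ell^2$. The following standard facts will be used freely.

\begin{itemize}
\item[$(a)$] \textbf{Duality}. A matrix $\xi$ over $E^*$ is a completely bounded matrix-valued map on $E$. For $x = \sum x_k \otimes v_k \in M_{a,b}(E)$ put $\pair{x}{\xi} = \sum x_k \otimes \xi(v_k)$. Then $\|\pair{x}{\xi}\| \le \|x\|\,\|\xi\|$, with equality for some $\xi \in M_{a,b}(E^*)$ of norm one. A map from a subspace of $E$ into $M_N$ attains its $cb$ norm on $N \times N$ matrices (Smith), and it extends to $E$ with the same $cb$ norm (Arveson--Wittstock).

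\item[$(b)$] \textbf{Haagerup product}. If $y = \sum y_l \otimes w_l \in M_{b,c}(F)$, let $x \odot y = \sum x_k y_l \otimes v_k \otimes w_l$. The norm of $z \in M_{a,c}(E \otimes_h F)$ is the infimum of $\|x\|\,\|y\|$ over $z = x \odot y$. This product is associative, injective and self-dual. In particular,
\begin{equation} \label{Selfdual}
\|z\| = \sup \|\pair{z}{\xi \odot \eta}\|
\end{equation}
over all $r$ and all $\xi \in M_{a,r}(E^*)$, $\eta \in M_{r,c}(F^*)$ of norm at most one.

\item[$(c)$] \textbf{The scale}. Contractions between Hilbert spaces are complete contractions $\cH[\theta] \to \cK[\theta]$, and $\cH[\theta] \otimes_h \cK[\theta] = (\cH \otimes_2 \cK)[\theta]$ completely isometrically. Let $C[\theta] = \ell^2[\theta]$. Then $C[\theta]^* = C[1-\theta]$, and the norm of $\sum x_k \otimes e_k$ over $C[\theta]$ is given by
\begin{equation} \label{Formula}
\|x\|_{[\theta]}^2 = \sup_{\rho,\sigma} \sum_k \tr \big( \rho^{\theta} x_k \sigma^{1-\theta} x_k^* \big),
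\end{equation}
where $\rho,\sigma$ are positive definite matrices of trace one. See Sections 2 and 8 of \cite{P1}.
\end{itemize}

\begin{definition}
\emph{The pair $(E,F)$ is \emph{$K$-commuting} if the flip $v \otimes w \mapsto w \otimes v$ from $E \otimes_h F$ to $F \otimes_h E$ and its inverse have $cb$ norm at most $K$. It is \emph{commuting} if this holds for some $K$.}
\end{definition}

By $(b)$, the pair is $K$-commuting if and only if
\begin{eqnarray}
\Big\| \sum_{i,j} x_i y_j \otimes \eta(w_j) \xi(v_i) \Big\| & \le & K \, \|x\|\,\|y\|\,\|\xi\|\,\|\eta\|, \label{T1} \\
\Big\| \sum_{i,j} y_j x_i \otimes \xi(v_i) \eta(w_j) \Big\| & \le & K \, \|x\|\,\|y\|\,\|\xi\|\,\|\eta\| \label{T2}
\end{eqnarray}
for all rectangular matrices $x = \sum x_i \otimes v_i$, $y = \sum y_j \otimes w_j$, $\xi$, $\eta$ over $E$, $F$, $E^*$, $F^*$ for which the products are defined.

By a \emph{homogeneous space} we mean an operator space $H$ isometric to $\ell^2$ on which every contraction is a complete contraction. Its dual and its opposite are again homogeneous. A \emph{tuple} is a finite family $x = (x_k)$ of scalar matrices of the same size, and we put
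$$\|x\|_H = \Big\| \sum_k x_k \otimes e_k \Big\|, \qquad x \boxtimes y = (x_k \otimes y_l)_{(k,l)}.$$
The norm does not depend on the enumeration of the index set, and it does not increase when a contraction acts on the index $k$. The diagonal tuple $\delta = (\eps_j \eps_j^*)_{j \le n}$ satisfies $\|\delta \boxtimes x\|_H = \|x\|_H$, because $\delta \boxtimes x$ is a direct sum of relabeled copies of $x$.

The next lemma is Pisier's version \cite{P2} of Dvoretzky's theorem. We recall the argument.

\begin{lemma} \label{Dvoretzky}
Let $E$ be an infinite-dimensional operator space. There is a homogeneous space $H$ with the following property. If $H_n$ is the span of $e_1,\ldots,e_n$, then for all $n$, $N$ and $\epsilon > 0$ there is a linear map $u: H_n \to E$ with $(1-\epsilon)\|x\| \le \|(1 \otimes u)x\| \le \|x\|$ for $x \in M_N(H_n)$.
\end{lemma}

\emph{Proof}. Dvoretzky's theorem gives maps $u_m: \ell^2_m \to E$ with $(1-\frac1m)\|h\| \le \|u_m h\| \le \|h\|$. For a tuple $x$, the function $f_x(U) = \|\sum x_k \otimes u_m U e_k\|$ on the unitary group $U(m)$ has Lipschitz constant at most $\sum \|x_k\|$. By concentration of measure, its variance tends to $0$ as $m \to \infty$. Define $\|x\|_H$ as the limit of its mean along a free ultrafilter. Given finitely many tuples, a single pair $(m,U)$ makes every $f_x(U)$ as close to $\|x\|_H$ as we wish. This gives Ruan's axioms and, applied to a fine net in the sphere of $M_N(H_n)$, the map $u$. The norms are invariant under unitaries on the index, and a finite contractive matrix is a convex combination of unitaries. $\blacksquare$

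\begin{remark} \label{Transfer}
\emph{We call $H$ a \emph{model} of $E$. Let $x$, $\xi$ be tuples of length $n$ with $\|x\|_H \le 1$ and $\|\xi\|_{H^*} < 1$. Take $N$ large and $\epsilon$ small. Then $\sum x_k \otimes u e_k$ has norm at most one and, by $(a)$, the map $u e_k \mapsto \xi_k$ extends to a complete contraction on $E$. Hence (\ref{T1}) and (\ref{T2}) pass to models: a $K$-commuting pair remains $K$-commuting when either member is replaced by a model.}
\end{remark}

For a homogeneous space $H$ and a finite sequence $w \ge 0$, let
$$\phi_H(w) = \|(\sqrt{w_k}\, \eps_k)_k\|_H^2, \quad c_H(m) = \|(\eps_k)_{k \le m}\|_H, \quad r_H(m) = \|(\eps_k^*)_{k \le m}\|_H.$$
The following facts are essentially known; compare \cite{JX}.

\begin{lemma} \label{Basic}
Let $H$ be a homogeneous space.
\begin{itemize}
\item[$1.$] $\|(\eps_j \otimes x_{jl})_{(j,l)}\|_H \le \|(x_{jl})_{(j,l)}\|_H$ for every doubly indexed tuple.
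\item[$2.$] $\phi_H$ and $\phi_{H^*}$ are mutually dual symmetric lattice norms. In particular, $c_H(m)\, c_{H^*}(m) = \sqrt m$.
\end{itemize}
The same assertions hold for rows.
\end{lemma}

\emph{Proof}. The direct sum of the tuples $(\omega_j x_{jl})$, over all choices of signs $\omega$, has the norm of $x$. Multiply it on the right by the normalized constant vector in the variable $\omega$. The result is $(h_j \otimes x_{jl})$ with orthonormal columns $h_j$, which proves 1.

For 2 we show that $\phi_H(w) = \sup \{\sum w_k v_k : \phi_{H^*}(v) \le 1\}$. Pairing the two column tuples gives one inequality. Conversely, by $(a)$ there are a tuple $\xi$ with $\|\xi\|_{H^*} \le 1$ and a unit vector $h$ such that $\phi_H(w) = \sum w_k v_k$, where $v_k = \|\xi_k h\|^2$. The columns $\eps_k \otimes \xi_k h$ are orthogonal, so 1 gives $\phi_{H^*}(v) \le 1$. The last identity follows by averaging $v$ over permutations. For rows, pass to the opposite space. $\blacksquare$

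\begin{lemma} \label{Recovery}
Let $X$, $Y$ be infinite-dimensional operator spaces. For every operator space $E$ and every $x \in M_{a,b}(E)$,
$$\|x\| = \sup \big\{ \|\alpha \odot x\|_{M_{1,b}(X \otimes_h E)} : \ \alpha \in M_{1,a}(X), \ \|\alpha\| \le 1 \big\}.$$
The same holds with columns over $Y$ on the right. Consequently, the $cb$ norm of a map $T: E \to F$ equals the norm of $I \otimes T \otimes I$ from $X \otimes_h E \otimes_h Y$ to $X \otimes_h F \otimes_h Y$.
\end{lemma}

\emph{Proof}. The supremum is at most $\|x\|$. Take $\zeta \in M_{a,b}(E^*)$ of norm one and a unit vector $\Psi \in \C^a \otimes \C^a$ with $\|\Psi^* \pair{x}{\zeta}\| = \|x\|$. Write $\Psi = \sum \sqrt{p_s}\, f_s \otimes g_s$ with orthonormal bases $(f_s)$, $(g_s)$. Let $H$ be a model of $X$. By lemma \ref{Basic} and Lozanovskii's factorization \cite{L}, the probability vector $p$ is a product $p_s = w_s v_s$ for which the row tuples $\alpha = (\sqrt{w_s} f_s^*)$ and $\beta = (\sqrt{v_s} g_s^*)$ satisfy $\|\alpha\|_H = \|\beta\|_{H^*} = 1$. Remark \ref{Transfer} turns them into rows over $X$ and $X^*$ with $\|\alpha\| \le 1$, $\|\beta\| \le 1+\epsilon$ and $\pair{\alpha}{\beta} = \Psi^*$. Now $\pair{\alpha \odot x}{\beta \odot \zeta} = \Psi^* \pair{x}{\zeta}$, and (\ref{Selfdual}) gives the formula. The right-hand version is symmetric, and the two together give the last assertion. $\blacksquare$

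\section{Homogeneous commuting pairs}

In this section and the next, $(H,L)$ is a $K$-commuting pair of homogeneous spaces. Thus (\ref{T1}) and (\ref{T2}) hold for tuples $x,y,\xi,\eta$ measured in $H,L,H^*,L^*$. Exchanging the two tensor factors in these inequalities, or transposing them, shows that
$$(L,H), \qquad (H^*,L^*), \qquad (H^{\mathrm{op}},L^{\mathrm{op}})$$
are $K$-commuting as well. Every estimate below can therefore be applied to these pairs.

\begin{lemma} \label{Columns}
Let $c$ be a tuple of columns or a tuple of rows. For every tuple $x$,
$$\|c \boxtimes x\|_L \le K \|c\|_H \|x\|_L \le K^2 \|c\|_L \|x\|_L.$$
\end{lemma}

\emph{Proof}. It is enough to treat columns. By the singular value decomposition we may take $c = (t_j \eps_j)_j$. Let $\|(\eta_{jl})\|_{L^*} \le 1$ and put $T_j = \sum_l x_l \otimes \eta_{jl}$. The pairing of $c \boxtimes x$ with $\eta$ is $\sum_j t_j \eps_j \otimes T_j$. Apply (\ref{T2}) to the tuples
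$$(t_i \eps_i \otimes 1)_i, \qquad (\eps_j \eps_j^* \otimes x_l)_{(j,l)}, \qquad (\eps_i \eps_i^* \otimes 1)_i, \qquad (\eps_j \otimes \eta_{jl})_{(j,l)}.$$
Their norms in $H$, $L$, $H^*$, $L^*$ are at most $\|c\|_H$, $\|x\|_L$, $1$, $1$, the last one by lemma \ref{Basic}. The sum in (\ref{T2}) is $\sum_j t_j \eps_j \otimes \eps_j \otimes T_j$, which has the same norm as the pairing. This proves the first inequality. Its case $x = 1$ for the pair $(L,H)$ gives the second. $\blacksquare$

\begin{lemma} \label{Exponents}
There are $\theta,\theta' \in [0,1]$ such that, for $G = H$ and $G = L$ and all $m \ge 1$,
$$K^{-1} \le \frac{c_G(m)}{m^{(1-\theta)/2}} \le K, \qquad K^{-1} \le \frac{r_G(m)}{m^{\theta'/2}} \le K.$$
The pair $(H^*,L^*)$ satisfies the same estimates with $1-\theta$ and $1-\theta'$.
\end{lemma}

\emph{Proof}. Lemma \ref{Columns} gives $c_L(mn) \le K c_H(m) c_L(n)$. The same estimate for the dual pair, combined with lemma \ref{Basic}, gives $c_L(mn) \ge K^{-1} c_H(m) c_L(n)$. Hence
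$$\big( K^{-1} c_H(m) \big)^j \le c_L(m^j) \le \big( K c_H(m) \big)^j.$$
The sequence $c_L$ is non-decreasing and $1 \le c_L(n) \le \sqrt n$. So any limit point $\gamma$ of $\log c_L(n)/\log n$ lies in $[0,1/2]$ and satisfies $K^{-1} m^\gamma \le c_H(m) \le K m^\gamma$. In particular $\log c_H(m)/\log m \to \gamma$, and exchanging $H$ and $L$ gives the same bounds for $c_L$. Put $\theta = 1-2\gamma$. Rows are treated alike, and the last assertion follows from lemma \ref{Basic}. $\blacksquare$

\medskip

For arbitrary tuples we can prove an inequality in the direction opposite to lemma \ref{Columns}.

\begin{proposition} \label{Super}
For all tuples $x$ and $y$,
$$\|x\|_L \, \|y\|_L \le K^4 \, \|x \boxtimes y\|_L.$$
\end{proposition}

\emph{Proof}. Let $\epsilon > 0$. By lemma \ref{Recovery} there is a row tuple $\alpha$ with $\|\alpha\|_H \le 1$ such that the row $\alpha \odot x$ over $H \otimes_h L$ has norm at least $(1-\epsilon)\|x\|_L$. Its image under the flip is a row over $L \otimes_h H$ of norm at least $(1-\epsilon)\|x\|_L/K$. By (\ref{Selfdual}) with $a = 1$, there are a \emph{row} tuple $\eta$ and a tuple $\xi$ with $\|\eta\|_{L^*}, \|\xi\|_{H^*} \le 1$ such that
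$$Z = \sum_{i,k} \alpha_i x_k \otimes \eta_k \xi_i \qquad \mbox{satisfies} \qquad \|Z\| \ge (1-\epsilon)^2 K^{-1} \|x\|_L.$$
Choose $y'$ with $\|y'\|_{L^*} \le 1$ and $\|\sum y_l \otimes y_l'\| = \|y\|_L$. Apply (\ref{T1}) to the tuples $(\alpha_i \otimes 1)$, $x \boxtimes y$, $(\xi_i \otimes 1)$ and $\eta \boxtimes y'$. Up to the order of the tensor factors, the sum is $Z \otimes \sum y_l \otimes y_l'$. Therefore
$$\|Z\| \, \|y\|_L \le K \, \|x \boxtimes y\|_L \, \|\eta \boxtimes y'\|_{L^*}.$$
Since $\eta$ is a row tuple, lemma \ref{Columns} for the dual pair bounds the last factor by $K^2$. $\blacksquare$

\section{The probabilistic estimate}

For a tuple $x$ we write
$$S_x = \sum_k x_k x_k^*, \qquad G_x = \big( \tr (x_k x_l^*) \big)_{k,l}, \qquad |x|^2 = \tr\, S_x = \tr\, G_x.$$
We shall bound $\|x\|_L$ from below by placing $x$ in (\ref{T2}) together with three tuples built from rows and columns, whose norms are known.

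\begin{lemma} \label{Splitting}
Let $x$ be a tuple of $n$ matrices of size $a \times b$, and let $m,q$ be positive integers with $mq \ge b$. Then
$$|x|^2 \le K^4 \, m^{1-(\theta+\theta')/2} \, n^{\theta/2} \sqrt{aq} \, \Big( \frac{\|S_x\|}{m} + \frac{\|G_x\|}{q} \Big)^{1/2} \|x\|_L.$$
\end{lemma}

\emph{Proof}. Adding zero columns, we may assume $\C^b = \C^m \otimes \C^q$. For $U \in U(b)$ let $y_k = x_k U$, so that $\|y\|_L = \|x\|_L$. Rearrange the entries of $y$ into the $am \times nq$ matrix
$$X_{(s,i),(k,t)} = (y_k)_{s,(i,t)} \qquad (s \le a, \ i \le m, \ k \le n, \ t \le q).$$

We first bound the trace norm of $X$. Let $V$ be a contraction of the same size with $\sum X_{(s,i),(k,t)} V_{(s,i),(k,t)} = \|X\|_{S^1}$. Consider the tuples
$$\alpha_i = \eps_i \otimes 1_q \in M_{b,q}, \quad \xi_i = (1_a \otimes \eps_i^*) V \in M_{a,nq}, \quad \eta_k = \eps_k \otimes 1_q \in M_{nq,q}.$$
They satisfy $\|\alpha\|_H = c_H(m)$, $\|\xi\|_{H^*} \le r_{H^*}(m)$ and $\|\eta\|_{L^*} = c_{L^*}(n)$. The $(s,t)$ entries of $y_k \alpha_i$ and $\xi_i \eta_k$ are $X_{(s,i),(k,t)}$ and $V_{(s,i),(k,t)}$. Hence
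$$\|X\|_{S^1} = \Big( \sum_{s \le a} \eps_s \otimes \eps_s \Big)^* \Big( \sum_{i,k} y_k \alpha_i \otimes \xi_i \eta_k \Big) \Big( \sum_{t \le q} \eps_t \otimes \eps_t \Big).$$
By (\ref{T2}) and lemma \ref{Exponents}, for every $U$,
\begin{equation} \label{Trace}
\|X\|_{S^1} \le K^4 \, m^{1-(\theta+\theta')/2} \, n^{\theta/2} \sqrt{aq} \, \|x\|_L.
\end{equation}

Now let $U$ be Haar distributed. Regard $y$ as a vector in $\C^a \otimes \C^n \otimes \C^m \otimes \C^q$. On the tensor square of this space, let $F_a, F_n, F_m, F_q$ exchange the two copies of the indicated factor. Then $\|X\|_{S^4}^4 = \langle F_a F_m (y \otimes y), y \otimes y \rangle$. Suppose $mq > 1$. The average of the conjugates of $F_m$ by $U \otimes U$ commutes with all $U \otimes U$, so it equals $\lambda 1 + \mu F_m F_q$. Taking traces on $\C^b \otimes \C^b$ against $1$ and $F_m F_q$ gives $\lambda b + \mu = q$ and $\lambda + \mu b = m$. Thus
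$$\lambda = \frac{m(q^2-1)}{m^2q^2-1} \le \frac1m, \qquad \mu = \frac{q(m^2-1)}{m^2q^2-1} \le \frac1q.$$
Since $x \otimes x$ is fixed by $F_a F_n F_m F_q$, we obtain
$$\mathbb{E} \|X\|_{S^4}^4 = \lambda \, \tr\, S_x^2 + \mu \, \tr\, G_x^2 \le |x|^2 \Big( \frac{\|S_x\|}{m} + \frac{\|G_x\|}{q} \Big).$$
The final bound also holds for $mq = 1$, when $XX^* = S_x$. Fix $U$ for which $\|X\|_{S^4}^4$ does not exceed it. H\"older's inequality gives $|x|^3 = \|X\|_{S^2}^3 \le \|X\|_{S^1} \|X\|_{S^4}^2$, and (\ref{Trace}) finishes the proof. $\blacksquare$

\begin{lemma} \label{Logarithm}
We have $\theta = \theta'$. Moreover, if $x$ is a tuple of $N \times N$ matrices and $\ell = 1 + 2\log_2 N$, then
$$\|x\|_{[\theta]} \le 4 K^4 \ell^{9/2} \, \|x\|_L.$$
\end{lemma}

\emph{Proof}. Apply lemma \ref{Splitting} to the diagonal tuple $\delta$ with $a = b = n = m^2$ and $q = m$. Here $S_\delta$ and $G_\delta$ are identity matrices, and we get $1 \le \sqrt2 K^4 m^{(\theta-\theta')/2}$ for every $m$. So $\theta \ge \theta'$. The dual pair gives the reverse inequality.

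Next we show that a tuple of $a \times b$ matrices with $a,b \le N$ satisfies
\begin{equation} \label{Block}
|x| \le 4 K^4 \ell^{7/2} \, a^{\theta/2} b^{(1-\theta)/2} \, \|x\|_L.
\end{equation}
Let $|x| = 1$. Using a unitary on the left and a unitary on the index, we may assume that $S_x$ and $G_x$ are diagonal with non-increasing entries. At most $N^2$ of the $x_k$ are then non-zero. Divide both the row numbers and the indices $k$ into the dyadic blocks $[2^s,2^{s+1})$. Each division has at most $\ell$ relevant blocks. So there are blocks $[a_0,2a_0)$ and $[n_0,2n_0)$, with $a_0 \le a$, such that the corresponding piece $y$ of $x$ has $|y|^2 \ge \ell^{-2}$. After padding with zeros, $y$ consists of $n_0$ matrices of size $a_0 \times b$, and
$$\|y\|_L \le \|x\|_L, \qquad \|S_y\| \le 1/a_0, \qquad \|G_y\| \le 1/n_0.$$
Indeed, $S_y$ and $G_y$ are dominated by the corresponding blocks of $S_x$ and $G_x$.

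The ranks of $S_y$ and $G_y$ are at most $n_0 b$ and $a_0 b$. Comparing with their traces, we see that
$$m_0 = \sqrt{n_0 b/a_0} \qquad \mbox{and} \qquad q_0 = \sqrt{a_0 b/n_0}$$
are at least $1/\ell$. Therefore $m = \lceil m_0 \rceil \le 2\ell m_0$ and $q = \lceil q_0 \rceil \le 2\ell q_0$. Since $m_0 q_0 = b$ and $a_0 m_0 = n_0 q_0$, lemma \ref{Splitting} applied to $y$ yields
\begin{eqnarray*}
\ell^{-2} & \le & K^4 (2\ell)^{3/2} \, m_0^{1-\theta} n_0^{\theta/2} \sqrt{a_0 q_0} \, \sqrt{2/(n_0 q_0)} \ \|x\|_L \\
& = & 4 K^4 \ell^{3/2} \, a_0^{\theta/2} b^{(1-\theta)/2} \, \|x\|_L.
\end{eqnarray*}
This proves (\ref{Block}).

Finally, let $\rho,\sigma$ be as in (\ref{Formula}). Order their eigenvalues decreasingly, and let $P_s$, $Q_t$ be the projections onto the dyadic blocks of eigenvectors. Their ranks are at most $2^s$ and $2^t$. Also $\rho^\theta \le \sum 2^{-s\theta} P_s$ and $\sigma^{1-\theta} \le \sum 2^{-t(1-\theta)} Q_t$. Hence
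$$\sum_k \tr \big( \rho^{\theta} x_k \sigma^{1-\theta} x_k^* \big) \le \sum_{s,t} 2^{-s\theta - t(1-\theta)} \big| (P_s x_k Q_t)_k \big|^2.$$
There are at most $\ell^2$ terms, and (\ref{Block}) bounds each by $16 K^8 \ell^7 \|x\|_L^2$. $\blacksquare$

\begin{proposition} \label{Homogeneous}
For $G = H$ and $G = L$, every tuple satisfies
$$K^{-4} \|x\|_{[\theta]} \le \|x\|_G \le K^4 \|x\|_{[\theta]}.$$
\end{proposition}

\emph{Proof}. By symmetry we take $G = L$. A tuple of $N \times N$ matrices is normed by a dual tuple of the same size. So lemma \ref{Logarithm} for the dual pair gives $\|x\|_L \le 4K^4 \ell^{9/2} \|x\|_{[\theta]}$. We apply this to the $j$-th power $x^{\boxtimes j}$, whose matrices have size $N^j$. Since $x \boxtimes y = (x \otimes 1) \odot (1 \otimes y)$, fact $(c)$ gives $\|x^{\boxtimes j}\|_{[\theta]} \le \|x\|_{[\theta]}^j$. By proposition \ref{Super},
$$\|x\|_L^j \le K^{4(j-1)} \|x^{\boxtimes j}\|_L \le 4 K^{4j} (1 + 2j \log_2 N)^{9/2} \, \|x\|_{[\theta]}^j.$$
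Taking $j$-th roots and letting $j \to \infty$ gives the upper estimate. The lower estimate is dual to the upper estimate for $L^*$. $\blacksquare$

\section{The commutation theorem and Grothendieck's problem}

It remains to return from the models to the original spaces. For $\theta = 1/2$ the following argument is close to the one in \cite{GP}.

\begin{lemma} \label{Return}
If $(E,C[\theta])$ is $D$-commuting, then $d_{cb}(E,\cH[\theta]) \le D^6$ for some Hilbert space $\cH$.
\end{lemma}

\emph{Proof}. For a finite matrix $z = (z_{st})$ over $E$, let $\nu(z)$ be the norm of $\sum e_s \otimes z_{st} \otimes e_t$ in $C[\theta] \otimes_h E \otimes_h C[\theta]$, and let $\|z\|_2^2 = \sum \|z_{st}\|^2$.

If $z$ is diagonal, then $\nu(z) = \|z\|_2$. To see this, assume $\|z\|_2 = 1$ and put $p_s = \|z_{ss}\|^2$, omitting zero entries. Factor $z$ as the row $(p_s^{\theta/2} e_s)$, times the diagonal matrix with entries $z_{ss}/\|z_{ss}\|$, times the column $(p_s^{(1-\theta)/2} e_s)$. By (\ref{Formula}) all three factors have norm one, so $\nu(z) \le 1$. The same estimate for $E^*$ and $1-\theta$ gives the reverse inequality by duality.

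Let $T$ be a scalar contraction acting on the index $(s,t)$. We can apply it by moving $E$ to the right, letting $T$ act on $C[\theta] \otimes_h C[\theta]$, and moving $E$ back. By $(c)$ this gives $\nu(Tz) \le D^2 \nu(z)$. Moving the entries of $z$ to the diagonal and back, we get
$$D^{-2} \|z\|_2 \le \nu(z) \le D^2 \|z\|_2.$$
Restricting instead to diagonal matrices, we find that every contraction on $\ell^2_n$ has norm at most $D^2$ on $\ell^2_n(E)$. By Kwapie\'n's criterion (\cite{K}; see \cite[Chapter 2]{P4} for the constant), $E$ has a Hilbert norm with $\|v\|_{\cH} \le \|v\| \le D^2 \|v\|_{\cH}$. By $(c)$, the norm $\nu$ for $\cH[\theta]$ is $(\sum \|z_{st}\|_{\cH}^2)^{1/2}$. Lemma \ref{Recovery} now shows that the identity $E \to \cH[\theta]$ has $cb$ norm at most $D^2$, and its inverse at most $D^4$. $\blacksquare$

\begin{theorem} \label{Main}
For infinite-dimensional operator spaces $E$ and $F$, the following are equivalent:
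\begin{itemize}
\item[$1.$] The flip $E \otimes_h F \to F \otimes_h E$ is a complete isomorphism.
\item[$2.$] There are $\theta \in [0,1]$ and Hilbert spaces $\cH$, $\cK$ such that $E$ and $F$ are completely isomorphic to $\cH[\theta]$ and $\cK[\theta]$.
\end{itemize}
If the pair is $K$-commuting, the isomorphisms can be chosen with distortion at most $K^{54}$.
\end{theorem}

\emph{Proof}. The implication $(2 \Rightarrow 1)$ follows from $(c)$. Suppose that $(E,F)$ is $K$-commuting, and let $H$, $L$ be models of $E$, $F$. By remark \ref{Transfer} the pairs $(H,L)$, $(E,L)$ and $(H,F)$ are $K$-commuting. Proposition \ref{Homogeneous}, applied to the first pair, puts $H$ and $L$ within distance $K^8$ of the same $C[\theta]$. The other two pairs then show that $(E,C[\theta])$ and $(F,C[\theta])$ are $K^9$-commuting, and lemma \ref{Return} applies. $\blacksquare$

\begin{corollary} \label{OH}
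An infinite-dimensional operator space $E$ is completely isomorphic to an $\OH$ space if and only if $(E,E^*)$ is commuting.
\end{corollary}

\emph{Proof}. Necessity follows from $(c)$. If the pair is commuting, then $E \simeq \cH[\theta]$, and so $(C[\theta],C[1-\theta])$ is commuting. The column norms of these spaces are $m^{(1-\theta)/2}$ and $m^{\theta/2}$. Lemma \ref{Exponents} forces $\theta = 1/2$. $\blacksquare$

\medskip

The endpoints of the scale are singled out by Grothendieck's problem. We write $\proj$ for the operator space projective tensor product.

\begin{theorem} \label{Grothendieck}
For operator spaces $E$ and $F$, the following are equivalent:
\begin{itemize}
\item[$1.$] The natural map $E \proj F \to E \otimes_{\min} F$ is a complete isomorphism.
\item[$2.$] One of the spaces is finite-dimensional, or both are completely isomorphic to column Hilbert spaces, or both are completely isomorphic to row Hilbert spaces.
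\end{itemize}
In particular, $1$ holds for $F = E^*$ only if $E$ is finite-dimensional.
\end{theorem}

\emph{Proof}. The implication $(2 \Rightarrow 1)$ is known. In finite dimensions one uses a basis, and for rows and columns see \cite[Section 9.3]{ER}. Assume 1 with both spaces infinite-dimensional. The two Haagerup structures on $E \otimes F$ lie between the minimal and the projective one, so all four are equivalent. By theorem \ref{Main}, $E \simeq \cH[\theta]$ and $F \simeq \cK[\theta]$. Hence the minimal and Haagerup norms are equivalent on $C[\theta] \otimes C[\theta]$.

The tensor $t_n = \sum_{k \le n} e_k \otimes e_k$ has Haagerup norm $\sqrt n$. Its minimal norm is the $cb$ norm of the identity $C[1-\theta]_n \to C[\theta]_n$. This norm is $\sqrt n$ for $\theta \in \{0,1\}$ and $1$ for $\theta = 1/2$. By interpolation and reiteration,
\begin{equation} \label{Min}
\|t_n\|_{C[\theta] \otimes_{\min} C[\theta]} \le n^{|\theta - 1/2|}.
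\end{equation}
Thus $\theta \in \{0,1\}$. When $F = E^*$ this is incompatible with the value $\theta = 1/2$ found in corollary \ref{OH}. $\blacksquare$

\section{The Kwapie\'n theorem with arbitrary coefficients}

We now give criteria which involve a single space, two of them in purely Banach space terms.

\begin{theorem} \label{Kwapien}
For an infinite-dimensional operator space $E$, the following are equivalent:
\begin{itemize}
\item[$1.$] $E$ is completely isomorphic to some $\cH[\theta]$.
\item[$2.$] The Banach space $E \otimes_h E \otimes_h E$ has type $2$ and cotype $2$.
\item[$3.$] The Banach space $X \otimes_h E \otimes_h Y$ has type $2$ and cotype $2$ for some infinite-dimensional operator spaces $X$, $Y$.
\item[$4.$] The exchange of the middle factors is bounded on $X \otimes_h E \otimes_h E \otimes_h Y$ for some infinite-dimensional operator spaces $X$, $Y$.
\item[$5.$] The flip is completely bounded on $E \otimes_h E$.
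\end{itemize}
\end{theorem}

\emph{Proof}. Fact $(c)$ gives $(1 \Rightarrow 2)$, and $(2 \Rightarrow 3)$ is trivial. Lemma \ref{Recovery} gives $(4 \Rightarrow 5)$. The flip is an involution, so theorem \ref{Main} gives $(5 \Rightarrow 1)$.

We prove $(3 \Rightarrow 4)$. By Kwapie\'n's theorem, $X \otimes_h E \otimes_h Y$ is isomorphic to a Hilbert space, and so is $E$. Let $H$, $L$ be models of $X$, $Y$. The Banach space norm of a product $W \otimes_h Z$ depends only on the norms of rows over $W$ and columns over $Z$. A row over an $n$-dimensional space is a row of length at most $n$ times a scalar coisometry, and similarly for columns. So, by lemma \ref{Dvoretzky} and injectivity, the spaces $H_n \otimes_h E \otimes_h L_n$ embed almost isometrically in $X \otimes_h E \otimes_h Y$ and are uniformly Hilbertian. Averaging over changes of signs in $H$ and $L$, we get
$$\Big\| \sum_{s,t} e_s \otimes z_{st} \otimes e_t \Big\|_{H \otimes_h E \otimes_h L}^2 \sim \sum_{s,t} \|z_{st}\|^2.$$
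Thus $H \otimes_h E \otimes_h L$ and $H \otimes_h L$ carry the Hilbert tensor norms, up to constants.

Let $E_0 \subset E$ be finite-dimensional and let $V: E_0 \otimes_2 \ell^2 \to \ell^2$ be unitary. Then $I \otimes V$ is an isomorphism from $H \otimes_h (E_0 \otimes_h L)$ onto $H \otimes_h L$, with constants independent of $E_0$. By lemma \ref{Recovery} with $b = 1$, the map $V: E_0 \otimes_h L \to L$ preserves the norms of all columns up to the same constants. Hence $I \otimes I \otimes V$ is a uniform isomorphism from $H \otimes_h E \otimes_h E_0 \otimes_h L$ onto $H \otimes_h E \otimes_h L$. It follows that the norm of $H \otimes_h E \otimes_h E \otimes_h L$ is equivalent to the Hilbert tensor norm, which gives 4. $\blacksquare$

\begin{corollary}
Let $E$ be infinite-dimensional. Every jointly completely bounded $4$-linear form on $E$ is completely bounded in the sense of Christensen and Sinclair if and only if $E$ is completely isomorphic to a row or a column Hilbert space.
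\end{corollary}

\emph{Proof}. The condition says that the projective and Haagerup norms are equivalent on $E^{\otimes 4}$. This holds for rows and columns. Conversely, it implies condition 4 above, so $E \simeq \cH[\theta]$. It also implies the equivalence of the two norms on $C[\theta] \otimes C[\theta]$. By (\ref{Min}) and duality, $t_n$ has projective norm at least $n^{1-|\theta-1/2|}$. Hence $\theta \in \{0,1\}$. $\blacksquare$

\medskip

We come back to the setting of \cite{GP}. A \emph{quantized orthonormal system} $\Phi$ is a family of random matrices $\varphi^\sigma: \Omega \to M_{d_\sigma}$, on a probability space without atoms, such that the functions $\sqrt{d_\sigma}\, \varphi^\sigma_{ij}$ are orthonormal. It is \emph{complete} if these functions span $L^2(\Omega)$, \emph{gaussian} if they are independent standard gaussians, and \emph{uniformly bounded} if $\|\varphi^\sigma\| \le \mathrm{M}$ almost surely for all $\sigma$. Given linearly independent sequences $(f_i)$, $(g_j)$ in operator spaces $X$, $Y$, we measure a matrix $A$ over $E$ by
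$$\|A\|_{X,Y} = \Big\| \sum_{i,j} f_i \otimes A_{ij} \otimes g_j \Big\|_{X \otimes_h E \otimes_h Y}.$$

\begin{corollary} \label{Systems}
Let $\Phi$ be uniformly bounded, complete or gaussian, with $\sup d_\sigma = \infty$. For an infinite-dimensional operator space $E$, the following are equivalent:
\begin{itemize}
\item[$1.$] $E$ is completely isomorphic to some $\cH[\theta]$.
\item[$2.$] For some choice of $X$, $Y$, $(f_i)$, $(g_j)$ we have, uniformly over finite sums,
$$\Big\| \sum_\sigma d_\sigma \tr (A^\sigma \varphi^\sigma) \Big\|_{L^2(\Omega;E)}^2 \sim \sum_\sigma d_\sigma \|A^\sigma\|_{X,Y}^2.$$
\end{itemize}
\end{corollary}

\emph{Proof}. For $(1 \Rightarrow 2)$ take $X = Y = C[\theta]$. Assume 2. Testing it on a single term shows that $\|a \otimes v\|_{X,Y} \sim \|a\|_{S^2} \|v\|$ for scalar matrices $a$. So, if $h_1,h_2,\ldots$ are $\Phi$-polynomials involving disjoint sets of indices $\sigma$,
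\begin{equation} \label{Blocks}
\Big\| \sum_n h_n v_n \Big\|_{L^2(\Omega;E)}^2 \sim \sum_n \|h_n\|_2^2 \|v_n\|^2.
\end{equation}

We claim that $E$ has type $2$ and cotype $2$. If $\Phi$ is complete, Lemma 4.1 of \cite{GP} provides such $h_n$ within $L^2$-distance $\epsilon 2^{-n}$ of a sequence of independent signs, and the claim follows for small $\epsilon$.

In the other cases take $h_n = d_{\sigma_n}^{-1/2} \sum_{i,j} \pm \varphi^{\sigma_n}_{ij}$ with distinct $\sigma_n$. Then $\|h_n\|_2 = 1$, and by averaging we can choose the signs so that $\|h_n\|_4 \le B$ uniformly. Hence $\|h_n\|_1 \ge B^{-2}$. With independent Steinhaus variables $\omega_n$, (\ref{Blocks}) gives $\mathbb{E}\|\sum \omega_n |h_n| v_n\|^2 \sim \sum \|v_n\|^2$. Jensen's inequality and the contraction principle yield type $2$. Next split $|h_n|$ at height $t$. The upper part has $L^2$ norm at most $B^2/t$, so by type $2$ its contribution can be absorbed when $t$ is large. The contraction principle for the lower part yields cotype $2$.

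So $E$ is isomorphic to a Hilbert space. Condition 2 for a single $\sigma$ now reads $\|A\|_{X,Y}^2 \sim \sum \|A_{ij}\|^2$. Since the degrees are unbounded, condition 3 of theorem \ref{Kwapien} holds for the closed spans of $(f_i)$ and $(g_j)$. $\blacksquare$

\begin{remark}
\emph{For $X = Y = \OH$ with its usual basis, condition 2 is the Banach $\Phi$-type $2$ and cotype $2$ of \cite{GP}. The tensor $t_n$ has norm $n^{3/4-\theta/2}$ in $\OH \otimes_h C[\theta]$, so in that case $\theta = 1/2$, in agreement with their theorem.}
\end{remark}

We close with the limits of these results and some questions.

\begin{itemize}
\item[$(\mathrm{a})$] Complete boundedness cannot be replaced by boundedness in theorems \ref{Main} and \ref{Grothendieck}. For every Banach space $B$ the flip is an isometry on $\min(B) \otimes_h \min(B)$. If $P$ is Pisier's space \cite{P0}, the minimal and projective norms on $\min(P) \otimes \max(P)$ are the classical injective and projective norms, and so they are equivalent.

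\item[$(\mathrm{b})$] When $E \neq F$, both flips are needed in theorem \ref{Main}, since the flip $\cH_r \otimes_h F \to F \otimes_h \cH_r$ is completely contractive for every $F$. By analogy with \cite{S}, suppose that the flip on $E \otimes_h F$ is completely bounded, with $E$ and $F$ infinite-dimensional. Is there a $\theta$ for which the flips on $E \otimes_h C[\theta]$ and on $C[\theta] \otimes_h F$ are completely bounded? We leave this open.

\item[$(\mathrm{c})$] We have not tried to optimize the exponent $54$, and we do not know its best value.
\end{itemize}

\end{document}
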